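\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\lea}{\lessapprox}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Sb}{\mathbf{S}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Kloosterman fractions with arbitrary numerators]{Kloosterman fractions with arbitrary numerators and primes in every residue class beyond the square-root barrier}
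\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the convolution of two arbitrary bounded sequences of lengths $M$ and $N$, where $MN=x$ and $x^{9/20+\eps}\le M\le x^{1/2-\eps}$. We show that it is equidistributed in all reduced residue classes at once, with a power saving, for almost all prime moduli of size up to $x^{1/2+\delta}$. Earlier estimates of this kind beyond $x^{1/2}$ need either a fixed residue class or moduli with a factor of prescribed size. We deduce that, for almost all such primes $q$, every reduced class modulo $q$ contains at least $3/10$ of its expected number of primes in $(x,2x]$. In particular, for almost all primes $q$ the least prime in every reduced class is at most $q^{2-\delta}$, whereas the generalized Riemann hypothesis gives $q^{2+\eps}$. The proof replaces one sequence by an average over three-term linear patterns, and shows that such averages do not correlate with Kloosterman fractions, whatever their numerators.
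\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{Previous results in the literature}
For a finitely supported arithmetic function $F$ and coprime integers $a$ and $q\ge1$, put
\[
\Delta(F;q,a):=\sum_{n\equiv a\bmod q}F(n)-\frac1{\varphi(q)}\sum_{(n,q)=1}F(n).
\]
Let $\alpha$ and $\beta$ be bounded sequences supported on $m\le M$ and $n\le N$, and let $x=MN$. Under mild hypotheses the large sieve gives a nontrivial bound for
\begin{equation}\label{eq:EH}
\sum_{Q<q\le2Q}\ \max_{(a,q)=1}|\Delta(\alpha*\beta;q,a)|
\end{equation}
when $Q$ is slightly smaller than $x^{1/2}$. This is the heart of the Bombieri--Vinogradov theorem. The Elliott--Halberstam conjecture, in its form for convolutions, predicts such a bound for $Q\le x^{1-\eps}$. The generalized Riemann hypothesis is not known to take one past $x^{1/2}$; accordingly, it bounds the least prime in a reduced class modulo $q$ only by $q^{2+\eps}$.

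The known results past $x^{1/2}$ are of two kinds. Those of the first kind give up the maximum in \eqref{eq:EH} and use one integer $a$ for all moduli, as in the work of Bombieri, Friedlander and Iwaniec \cite{BFI}. Fouvry and Radziwi{\l}{\l} treated very unbalanced convolutions \cite{FR} and nearly balanced ones \cite{FR2} in this setting, reaching the level $x^{17/33-\eps}$. Their tool was the estimate for Kloosterman fractions of Bettin and Chandee \cite{BC}, which refines that of Duke, Friedlander and Iwaniec \cite{DFI}. Wright \cite{Wr} widened the nearly balanced range. By sharpening the estimate of \cite{BC}, Dong, Robles and Zeindler \cite[Theorems~1.4 and~1.5]{DRZ} reached $x^{14/27-\eps}$ in both problems, and Pascadi \cite{Pa} reached $x^{207/389-\eps}$ in the unbalanced one.

The fixed residue is essential to these arguments. In the nearly balanced case one meets the phase $ha\overline{n_1}/q$ with $q=(n_1-n_2)/r$, and reciprocity turns it into the Kloosterman fraction $ahr\overline{n_2}/n_1$. If $a$ may depend on $q$, the numerator becomes an arbitrary function of $n_1-n_2$, and none of the estimates above applies.

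Results of the second kind exploit a factorization of the modulus, following Zhang \cite{Zh} and the Polymath project \cite{Po}. The closest to ours are due to Maynard \cite{Ma}, who retained the maximum over $a$. He bounded \eqref{eq:EH} for $Q=x^{1/2+\delta}$ and $M$ in a range just below $x^{1/2}$, for moduli with a factor of suitable size. He also found the expected order of magnitude of primes in every reduced class, for almost all $q\le x^{1/2+\delta}$ having a divisor in $[x^{2/5+\delta},x^{3/7}]$, see \cite[Corollary~1.4]{Ma}. Such methods say nothing about prime moduli.

\subsection{New results}
We keep the maximum over $a$ and treat prime moduli. From now on the letter $q$ denotes a prime, and
\[
\Ecal(F;Q):=\sum_{\substack{Q<q\le2Q\\ q\text{ prime}}}\ \max_{q\nmid a}|\Delta(F;q,a)|.
\]

\begin{theorem}\label{thm:main}
Let $0<\eps\le1/40$ and $\delta=\eps/5000$. Let $M,N$ be positive integers, put $x=MN$, and suppose that
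\[
x^{9/20+\eps}\le M\le x^{1/2-\eps},\qquad x^\delta\le Q\le x^{1/2+\delta}.
\]
If $\alpha$ and $\beta$ are complex sequences bounded by $1$ and supported on $m\le M$ and $n\le N$, then
\[
\Ecal(\alpha*\beta;Q)\ll_\eps x^{1-\delta}.
\]
\end{theorem}

No Siegel--Walfisz hypothesis is needed, because the moduli are large primes. Since a power is saved, divisor-bounded sequences are covered too. To our knowledge this is the first bound for \eqref{eq:EH} past $x^{1/2}$, for two arbitrary sequences, that uses no factorization of the moduli. The range of $M$ is wide enough to detect primes.

\begin{theorem}\label{thm:primes}
There is an absolute constant $\delta>0$ with the following property. If $x^{1/2-\delta}\le Q\le x^{1/2+\delta}$, then all but $O(Qx^{-\delta})$ primes $q\in(Q,2Q]$ satisfy
\[
\pi(2x;q,a)-\pi(x;q,a)\ge\frac3{10}\cdot\frac{x}{\varphi(q)\log x}\qquad\text{for every }a\not\equiv0\bmod q.
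\]
\end{theorem}

Taking $x=Q^{2-\delta}/2$ in each dyadic range of moduli, we see that Linnik's exponent is smaller than $2$ for almost all prime moduli.

\begin{corollary}
There is an absolute constant $\delta>0$ such that, for all but $O(Q^{1-\delta})$ primes $q\le Q$, every reduced residue class modulo $q$ contains a prime $p\le q^{2-\delta}$.
\end{corollary}

These results are unconditional and effective. They do not prove the Elliott--Halberstam conjecture for the primes at any level above $1/2$, since Theorem~\ref{thm:primes} is a lower bound and not an asymptotic formula.

\subsection{Ideas of the proofs}
Put $R=N/Q$. A residue class modulo $q$ meets $[1,N]$ in a progression with about $R$ terms. Call the class biased if the average of $\beta$ on this progression is far from the mean of $\beta$. By the large sieve, at most a proportion of about $1/R$ of all classes are biased. Theorem~\ref{thm:main} concerns the classes $a_q\overline m$ with $m\le M$. They form a proportion $M/Q$, which drops below $1/R$ exactly when $Q$ passes $x^{1/2}$. Counting therefore cannot rule out that they are all biased, and we have to use the structure of the biased classes.

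After removing its periodic components of small period, we replace $\beta$ by a function $f$. Let $E_vf(n)$ be the average of $f$ along the progression through $n$ with difference $v$. By means of the resolvent of a positive operator we construct a function
\[
g(n)\approx\frac1Q\sum_{Q<v\le2Q}|E_vf(n)|^2\,E_vf_1(n)
\]
that is no larger than $f$ in $\ell^2$ and has nearly the same average as $f$ on most biased classes. The auxiliary function $f_1$ may be about $R$ times larger than $f$. Apart from degenerate terms, $g(n)$ is an average of products $f_1(n+r_1v)f(n+r_2v)\overline{f(n+r_3v)}$. It is thus a dual function in the sense of Green and Tao \cite{GT}, and the decomposition belongs to the circle of ideas described by Gowers \cite{Go}. Here it matters that the norm of $g$ does not grow, because the large sieve is later applied to $g$.

Next we majorize the set $\{a_q\overline m:m\le M\}$ by a short sum of the functions $y\mapsto\e(ha_q\overline y/q)$. These are Gowers uniform for every numerator, as shown in much greater generality by Fouvry, Kowalski and Michel \cite{FKM1}. One therefore expects them to be orthogonal to $|E_qg|^2$. We prove this with a single application of the Cauchy--Schwarz inequality followed by Fourier analysis, and an average over the slopes $r_i$ gives a further gain. The outcome is that $g$ is no more biased on the classes $a_q\overline m$ than on a typical class, provided that $R<Q^{1/10-\eps}$.

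For Theorem~\ref{thm:primes} we add an estimate for $\alpha*\beta*1$, the convolution that occurs in Iwaniec's work on the Brun--Titchmarsh theorem \cite{Iw}. We derive it from Young's large sieve for rationals \cite{Yo}. A minorant for the primes is then built from four terms of Linnik's identity, within the framework of Harman's sieve \cite{Ha}. All the numerical estimates can be checked by hand.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects the inputs from the literature. Section~\ref{sec:argument} reduces Theorem~\ref{thm:main} to a bound for a correlation sum, which is established in Section~\ref{sec:corr}. Section~\ref{sec:app} contains the proof of Theorem~\ref{thm:primes}, and Section~\ref{sec:conclusion} describes what remains open.

\subsection{Notation}
We write $\e(t)=e^{2\pi it}$, and $n\sim N$ means $N<n\le2N$. A bar over an integer denotes its inverse modulo $q$. The least prime factor of $n$ is $P^-(n)$, with $P^-(1)=\infty$. The parameter $x$ is large, and $A\lea B$ means $|A|\le x^{o(1)}B$. Implied constants may depend on $\eps$ unless they are called absolute. We put
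\[
\kappa_X(\xi):=\big(1+X\operatorname{dist}(\xi,\Z)\big)^{-1}.
\]
For a function $G$ on $\Z/v\Z$, we write $\E G$ or $\E_yG(y)$ for its mean, and
\[
\widehat G(b)=\E_yG(y)\e(-by/v),\qquad \|G\|_2^2=\E|G|^2,\qquad \|G\|_A=\sum_{b\bmod v}|\widehat G(b)|.
\]
For a function $F$ on the integers of $[1,N]$, we let $\|F\|_A$ be the infimum of the total variations of the measures $\nu$ on $\R/\Z$ with $F(n)=\int\e(\theta n)\,d\nu(\theta)$ for $1\le n\le N$. Both norms $\|\cdot\|_A$ are submultiplicative. For finitely supported $F$ on $\Z$ we put $\widehat F(\theta)=\sum_nF(n)\e(-\theta n)$.

\section{Preliminary lemmas}\label{sec:prelim}

\subsection{The large sieve and separation of variables}
We use freely the additive large sieve, its dual and the multiplicative large sieve, see \cite[Chapter~7]{IK}.

\begin{lemma}\label{lem:ls}
Let $F$ be supported on $[1,X]$, and put $P_q(y)=\sum_{n\equiv y\bmod q}F(n)-q^{-1}\sum_nF(n)$. Then
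\[
\sum_{q\sim Q}\sum_{y\bmod q}|P_q(y)|^2\ll\Big(Q+\frac XQ\Big)\sum_n|F(n)|^2,
\qquad
\Ecal(F;Q)^2\ll(Q^2+X)\sum_n|F(n)|^2.
\]
\end{lemma}
\begin{proof}
By Parseval's identity the sum over $y$ equals $q^{-1}\sum_{0<b<q}|\widehat F(b/q)|^2$, so the first bound is the large sieve. The second follows from the Cauchy--Schwarz inequality and the identity
\begin{equation}\label{eq:DeltaP}
\Delta(F;q,a)=P_q(a)+P_q(0)/(q-1).\qedhere
\end{equation}
\end{proof}

\begin{lemma}\label{lem:sep}
For each fixed $C$ there is a function $\Psi$ with $\int_\R|\Psi|\ll\log x$ such that
\[
\ind_{U<V}=\int_\R\Psi(t)(V/U)^{it}\,dt
\]
for all positive integers $U,V\le x^C$.
\end{lemma}
\begin{proof}
Apply Fourier inversion, at the point $\log(V/U)$, to the piecewise linear function that equals $1$ on $[x^{-C}/2,C\log x]$ and vanishes outside $(0,2C\log x)$.
\end{proof}

\subsection{A majorant made of Kloosterman fractions}
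Let $S(a,b;q)$ be the Kloosterman sum. Besides Weil's bound for exponential sums with rational functions, we need the following consequence of the work of Deligne and Katz, see \cite[Proposition~3.2]{FGKM} or \cite[Section~3]{FKM2}. If $a_1,\dots,a_4$ are nonzero modulo $q$ and some residue class occurs among them an odd number of times, then
\begin{equation}\label{eq:katz}
\sum_{0<b<q}\ \prod_{i=1}^4S(a_i,b;q)\ll q^{5/2}.
\end{equation}

\begin{lemma}\label{lem:W}
Let $q\nmid a$ and let $H\le q^{1/4}$ be a positive integer. Define $W:\Z/q\Z\to\R$ by $W(0)=0$ and
\[
W(y)=\sum_{0<|h|<H}\Big(1-\frac{|h|}H\Big)\e\Big(\frac{ha\overline y}q\Big)\qquad(y\ne0),
\]
and put $W_t(y)=W(y)W(y+t)$. Then $1+W\ge0$, and $1+W(a\overline m)\gg H$ for $1\le m\le q/(2H)$. Moreover
\[
\|W\|_2^2\ll H,\qquad \widehat W(b)\ll\frac H{\sqrt q},\qquad \sum_{b\bmod q}|\widehat W(b)|^4\ll\frac{H^2}q,\qquad \widehat{W_t}(b)\ll\frac{H^2}{\sqrt q}\quad(t\ne0).
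\]
\end{lemma}
\begin{proof}
For $y\ne0$, the number $1+W(y)$ is the Fej\'er kernel of order $H$ at $a\overline y/q$. This gives the first two claims and, by orthogonality, the bound for $\|W\|_2$. We have
\[
\widehat W(b)=\frac1q\sum_{0<|h|<H}\Big(1-\frac{|h|}H\Big)S(ha,-b;q),
\]
so Weil's bound gives the estimate for $\widehat W(b)$. In the fourth power, \eqref{eq:katz} applies to all but $O(H^2)$ quadruples of frequencies. Hence the fourth moment is $O(H^2q^{-1}+H^4q^{-3/2})=O(H^2/q)$. Finally, $q\widehat{W_t}(b)$ is a combination of $O(H^2)$ sums
\[
\sum_{y\ne0,-t}\e\Big(\frac{ha\overline y+h'a\overline{(y+t)}-by}q\Big).
\]
For $t\ne0$ the rational function has a simple pole at $0$, so each sum is $O(\sqrt q)$.
\end{proof}

\subsection{The large sieve for rationals}
Let $c_\xi$ be complex numbers indexed by the nonzero fractions $\xi=A/B$, in lowest terms, with $|AB|\le X$. Young's theorem \cite[Theorem~1.2]{Yo}, after a dyadic decomposition, gives for every $\eta>0$
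\begin{equation}\label{eq:young}
\sum_{q\sim Q}\ \sum_{0<y<q}\bigg|\sum_{\xi:\ q\nmid AB}c_\xi\,\e\Big(\frac{yA\overline B}q\Big)\bigg|^2\ll_\eta(Q^2+X)^{1+\eta}\sum_\xi|c_\xi|^2.
\end{equation}
Moments of short Kloosterman sums are usually bounded by counting sums of reciprocals to a single modulus, as in \cite{BG}. On average over $q$ we can use \eqref{eq:young} instead.

\begin{lemma}\label{lem:fourth}
Let $1\le K\le M$ and $4KM\le Q\le x$, and let $|c(h,m)|\le1$. Then
\[
\sum_{q\sim Q}\ \sum_{0<y<q}\bigg|\sum_{0<|h|\le K}\sum_{m\sim M}c(h,m)\,\e\Big(\frac{yh\overline m}q\Big)\bigg|^4\lea(Q^2+KM^3)K^2M^2.
\]
\end{lemma}
\begin{proof}
Let $r(\xi)$ be the number of representations $\xi=h_1/m_1+h_2/m_2$. If $\xi=A/B\ne0$ has one, then $|A|\le4KM<q$, $q\nmid B$ and $|AB|\le16KM^3$. The divisor bound gives $r(0)\lea KM$. After squaring the inner sum and applying \eqref{eq:young}, it therefore suffices to show that $\sum_{\xi\ne0}r(\xi)^2\lea K^2M^2$.

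In a representation of $A/B$, the least common multiple $\ell$ of $m_1,m_2$ is a multiple of $B$. Given $m_1,m_2$ with greatest common divisor $g\le4M^2/\ell$, the integer $h_1$ is determined modulo $m_1/g$. As $K\le M$, it has $O(g)$ possible values. Summing over $\ell$ and its divisors $m_1,m_2$ gives $r(A/B)\lea M^2/B$. Consequently
\[
\sum_{\xi\ne0}r(\xi)^2\lea\sum_{h_1m_2+h_2m_1\ne0}(h_1m_2+h_2m_1,\,m_1m_2).
\]
Write $m_i=gk_i$ with $(k_1,k_2)=1$. The summand is at most $g\,(h_1k_2+h_2k_1,g)(h_1,k_1)(h_2,k_2)$. For $g\sim G$, the sum over $g$ of the first two factors is $\lea G^2$. The sum of $(h_i,k_i)$ over $k_i\le2M/G$ is $\lea M/G$. Thus each dyadic range of $g$ contributes $\lea K^2M^2$.
\end{proof}

\section{The argument for the bilinear estimate}\label{sec:argument}
Let the notation be that of Theorem~\ref{thm:main}, and put
\[
Z=x^{\eps/1000},\qquad D=Z^{70},\qquad R=N/Q,\qquad H=\lfloor Q/(2M)\rfloor.
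\]
All nonprincipal characters to a prime modulus are primitive, so the multiplicative large sieve gives
\[
\Ecal(\alpha*\beta;Q)\ll x/Q+(xN)^{1/2}+Qx^{1/2}.
\]
This proves the theorem when $Q^2\le x/Z$. In this section and the next we may therefore assume that $x/Z\le Q^2\le xZ$. Then
\begin{equation}\label{eq:ranges}
Z^{500}\le R\le Q^{1/10-\eps},\qquad H\asymp Q/M,\qquad R/Z\le Q/M\le RZ.
\end{equation}

For each $q\sim Q$ choose $a_q$ attaining the maximum in $\Ecal(\alpha*\beta;Q)$. Let $S_q=\{a_q\overline m:m\le M\}\subset\Z/q\Z$, and let $W^{(q)}$ be the function of Lemma~\ref{lem:W} with $a=a_q$. For nonnegative functions $\Phi_q$ on $\Z/q\Z$ that lemma gives
\begin{equation}\label{eq:S}
\Sb[\Phi_q]:=\frac1{QM}\sum_{q\sim Q}\sum_{y\in S_q}\Phi_q(y)\ll\frac1Q\sum_{q\sim Q}\E\big[(1+W^{(q)})\Phi_q\big].
\end{equation}

Let $\Hcal$ be the space of functions on $\Z$ supported on $[1,N]$. We give it the inner product $\av{f,g}=N^{-1}\sum_nf(n)\overline{g(n)}$ and the corresponding norm $\|f\|$, and we write $\av f=N^{-1}\sum_nf(n)$. A formula defining an element of $\Hcal$ is meant for $1\le n\le N$ only. For integers $v\sim Q$, not necessarily prime, put
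\[
E_vf(n)=\frac1R\sum_{n'\equiv n\bmod v}f(n'),\qquad E_v'f(n)=\frac1R\sum_{0<|r|<R}f(n+rv).
\]
Then $E_vf$ has period $v$, and $E_v'f=E_vf-f/R$ on $[1,N]$. For $g\in\Hcal$, Lemma~\ref{lem:ls} gives
\[
\frac1{Q^2}\sum_{q\sim Q}\sum_{y\bmod q}\Big|E_qg(y)-\frac Qq\av g\Big|^2\ll\frac{\|g\|^2}R.
\]
In view of \eqref{eq:ranges}, it follows that
\begin{equation}\label{eq:lsE}
\frac1Q\sum_{q\sim Q}\E|E_qg|^2\ll|\av g|^2+\frac{\|g\|^2}R,\qquad \Sb\big[|E_qg|^2\big]\ll Z\|g\|^2.
\end{equation}

The main auxiliary result is the following bound, proved in Section~\ref{sec:corr}.

\begin{theorem}\label{thm:corr}
Let $f_1,f\in\Hcal$ with $|f|\le B$, and let $c_q$ be complex numbers with $|c_q|\le C$. Define $g_1\in\Hcal$ by
\begin{equation}\label{eq:g1}
g_1=\frac1Q\sum_{v\sim Q}|E_v'f|^2\,E_v'f_1.
\end{equation}
Then
\[
\frac1Q\sum_{q\sim Q}\Big|\E\big[W^{(q)}\,|E_qg_1+c_q|^2\big]\Big|\lea\big(B^2\|f_1\|+C\big)^2\Big(H+\frac{H^2}R\Big)^{1/2}Q^{-1/4}.
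\]
\end{theorem}

\subsection{Removing the small periods}
The difference $v$ in \eqref{eq:g1} runs over all integers, so we first take out of $\beta$ its components with small period. For $d\le D$ put
\[
\beta_d(n)=\frac1N\sum_{\substack{b\bmod d\\(b,d)=1}}\widehat\beta(b/d)\,\e(bn/d).
\]
For the rest of this section, $f:=\beta-\sum_{d\le D}\beta_d\in\Hcal$ and $w_v:=|E_vf|^2$.

\begin{lemma}\label{lem:f}
We have $|f|\lea D$, $\|f\|\ll1$ and $\av f\ll D^4/N$. For $v\sim Q$, $q\sim Q$ and $q\nmid y$,
\[
w_v\lea1,\qquad \frac1Q\sum_{v\sim Q}\E w_v\ll\frac1D,\qquad \Delta(\beta;q,y)=R\,E_qf(y)+O(D^3).
\]
\end{lemma}
\begin{proof}
By M\"obius inversion,
\[
\beta_d(n)=\sum_{k\mid d}\mu(d/k)\,\frac kN\sum_{n'\equiv n\bmod k}\beta(n').
\]
Hence $|\beta_d|\le2\tau(d)$ and $|f|\lea D$. The large sieve and its dual give $\|f\|\ll1$. If $d\nmid v$, then $\beta_d$ sums to zero over any $d$ consecutive terms of a progression with difference $v$. Therefore
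\[
E_vf=E_v\beta-\frac Qv\sum_{d\mid v,\ d\le D}\beta_d+O(D^3/R).
\]
This gives $w_v\lea1$. For $v=q$ only $d=1$ occurs, and \eqref{eq:DeltaP} gives the formula for $\Delta(\beta;q,y)$.

The fractions with denominator at most $D$ are $D^{-2}$-spaced, so $\widehat f(b/d)\ll D^4$ for $d\le D$. This includes the bound for $\av f$. By Parseval's identity,
\[
\frac1Q\sum_{v\sim Q}\E w_v\ll\frac1{N^2}\sum_{d\le2Q}\frac1d\sum_{(b,d)=1}|\widehat f(b/d)|^2.
\]
The terms with $d\le D$ are negligible. By the large sieve those with $d\sim D'$ contribute $O(1/D'+D'/N)$, and the dyadic ranges between $D$ and $2Q$ add up to $O(1/D+1/R)$.
\end{proof}

\subsection{Points lying on many biased progressions}
Put
\[
\omega=\frac1Q\sum_{v\sim Q}w_v\in\Hcal,\qquad \Bcal=\{n\le N:\omega(n)>Z^{-3}\}.
\]
At the points of $\Bcal$ we shall not be able to replace $E_v$ by $E_v'$. The next lemma shows that few of the classes in $S_q$ contain such a point.

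\begin{lemma}\label{lem:B}
We have $\displaystyle\frac1{QM}\sum_{q\sim Q}\#\{n\in\Bcal:n\bmod q\in S_q\}\lea\frac1Z$.
\end{lemma}
\begin{proof}
The bound for $\widehat W$ in Lemma~\ref{lem:W} gives $\sum_{n\le N}W^{(q)}(n)\e(\theta n)\lea NHQ^{-1/2}$ for all $\theta$. By \eqref{eq:ranges} and \eqref{eq:S}, every $F\ge0$ in $\Hcal$ therefore satisfies
\begin{equation}\label{eq:F}
\frac1{QM}\sum_{q\sim Q}\ \sum_{n\bmod q\in S_q}F(n)\lea R\av F+ZR^{-3}\|F\|_A.
\end{equation}

For $d\mid v$ let $w_{v,d}$ be the part of the Fourier expansion of $w_v$ whose frequencies have exact denominator $d$. Put $\omega_d=Q^{-1}\sum_{v\sim Q,\,d\mid v}w_{v,d}$, so that $\omega=\sum_{d\le2Q}\omega_d$. M\"obius inversion gives $|w_{v,d}|\le\tau(d)\max w_v$, and positivity gives $|w_{v,d}|\le d\,\E w_v$. By Lemma~\ref{lem:f},
\begin{equation}\label{eq:omegad}
\omega_d\lea\min(1/d,\ d/D),\qquad \|\omega_d\|_A\le d^{1/2}\max|\omega_d|\lea d^{-1/2}.
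\end{equation}
Let $\omega'=Q^{-1}\sum_{v\sim Q}|E_v'f|^2$, so that $\omega-\omega'\lea D/R$. The terms with $d\le Z^{30}$ contribute $\lea Z^{-10}$ to $\omega$. Hence at each $n\in\Bcal$ one of the functions
\[
\Omega_\infty=\omega'-\sum_{d\le R}\omega_d,\qquad \Omega_{D'}=\sum_{d\sim D',\ d\le R}\omega_d\qquad(D'=2^iZ^{30}\le R,\ i\ge0)
\]
has absolute value $\gg Z^{-3}/\log x$. We apply \eqref{eq:F} to a power of each of them.

\emph{Large denominators.} By the Cauchy--Schwarz inequality, $\E|\omega_d|^2\ll(dQ)^{-1}\sum_{v\sim Q,\,d\mid v}\E|w_{v,d}|^2$. For $R\le D'\le2Q$ the dual large sieve then gives
\[
\Big\|\sum_{d\sim D'}\omega_d\Big\|^2\ll\Big(\frac1{D'}+\frac{D'}N\Big)\frac1Q\sum_{v\sim Q}\E w_v^2\lea\frac1{RD}.
\]
So $\|\Omega_\infty\|^2\lea1/(RD)$. For $rr'\ne0$, Fourier inversion and Schur's test bound the norm $\|\cdot\|_A$ of $n\mapsto Q^{-1}\sum_{v\sim Q}f(n+rv)\overline{f(n+r'v)}$ by a constant times
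\[
\iint|\widehat f(\theta)\widehat f(\theta')|\,\kappa_Q(r\theta-r'\theta')\,d\theta\,d\theta'\lea\frac NQ=R.
\]
Thus $\|\Omega_\infty\|_A\lea R$. For $F=(Z^3\Omega_\infty)^2$, the right side of \eqref{eq:F} is $\lea Z^6/D+Z^7/R\ll1/Z$.

\emph{Intermediate denominators.} Let $k$ be the least integer with $(D'Z^{-6})^k\ge RZ$; it is bounded in terms of $\eps$. Since $D'\ge Z^{30}$ we have $D'Z^6\le(D'Z^{-6})^{3/2}$, and so
\[
(D'Z^6)^k\le(RZ)^{3/2}D'Z^6\le R^{5/2}Z^8.
\]
Take $F=(Z^3\Omega_{D'})^{2k}$. By \eqref{eq:omegad}, $\|F\|_A\lea R^{5/2}Z^8$. A product $\omega_{d_1}\cdots\omega_{d_{2k}}$ is $\lea D'^{-2k}$ and has period $d_1\cdots d_{2k}$. Its mean over a period vanishes unless $d_1\cdots d_{2k}$ is squarefull, which happens for $\lea D'^k$ tuples. As $N\ge R^{11}$, we get
\[
\av F\lea Z^{6k}\big(D'^{-k}+D'^{2k}/N\big)\ll1/(RZ).
\]
The right side of \eqref{eq:F} is again $\lea1/Z$.
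\end{proof}

\subsection{Theorem~\ref{thm:corr} implies Theorem~\ref{thm:main}}
Define an operator on $\Hcal$ by
\[
\Acal u=\frac1Q\sum_{v\sim Q}w_v\,E_vu+\av u.
\]
It is positive semidefinite, because
\begin{equation}\label{eq:form}
\av{\Acal u,u}=\frac1{Q^2}\sum_{v\sim Q}\sum_{y\bmod v}w_v(y)|E_vu(y)|^2+|\av u|^2.
\end{equation}
Put
\[
\lambda=\frac1{RZ^2},\qquad f_1=(\Acal+\lambda)^{-1}f,\qquad u=\lambda f_1,\qquad g=\Acal f_1,
\]
so that $f=u+g$. By the spectral theorem,
\begin{equation}\label{eq:spec}
\|u\|\ll1,\qquad\|g\|\ll1,\qquad\av{\Acal u,u}\ll\lambda.
\end{equation}
Keeping only prime $v$ and $y\in S_v$ in \eqref{eq:form}, we obtain
\begin{equation}\label{eq:u}
\Sb\big[|E_qf|^2|E_qu|^2\big]\ll\lambda Q/M\le1/Z.
\end{equation}

Write $g=g_1+c+h$, where $g_1$ is given by \eqref{eq:g1} and $c=\av{f_1}$. By \eqref{eq:form} and \eqref{eq:spec}, $c\ll\lambda^{-1/2}$. We have
\[
h=\frac1Q\sum_{v\sim Q}\Big(\big(|E_vf|^2-|E_v'f|^2\big)E_vf_1+|E_v'f|^2\,\frac{f_1}R\Big).
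\]
Since $E_vf-E_v'f\lea D/R$, it follows that
\[
h\lea\frac D{RQ}\sum_{v\sim Q}|E_vf||E_vf_1|+\frac{D^2}{R^2}\Big(|f_1|+\frac1Q\sum_{v\sim Q}|E_vf_1|\Big)+\frac{\omega|f_1|}R.
\]
By the Cauchy--Schwarz inequality the first term has norm $\ll DR^{-1}\av{\Acal f_1,f_1}^{1/2}\ll DZR^{-1/2}$. The second has norm $\ll D^2R^{-2}\|f_1\|\ll D^2Z^2/R$. The third equals $Z^2\omega|u|$. Here $\omega\le Z^{-3}$ outside $\Bcal$, while $\omega\lea1$ and $\|\omega\|^2\lea1/D$ by Lemma~\ref{lem:f}. If $h_1$ denotes the restriction of $h$ to the complement of $\Bcal$, we conclude that
\[
\|h_1\|\lea1/Z,\qquad\|h\|\lea Z^2,\qquad\av h\lea1/Z.
\]
In particular \eqref{eq:lsE} gives
\begin{equation}\label{eq:h}
\Sb\big[|E_qh_1|^2\big]\lea1/Z.
\end{equation}

The function $g_1+c=f-u-h$ has norm $\lea Z^2$ and mean $\lea1/Z$, since $\av u\ll\lambda^{1/2}$. Also
\[
E_q(g_1+c)=E_qg_1+cQ/q+O(ZR^{-1/2}).
\]
Apply \eqref{eq:S} to $|E_qg_1+cQ/q|^2$. The contribution of the constant $1$ is $\lea Z^{-2}$ by the first bound in \eqref{eq:lsE}. By Theorem~\ref{thm:corr} and \eqref{eq:ranges}, the contribution of $W^{(q)}$ is
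\begin{equation}\label{eq:critical}
\lea(D^2RZ^2)^2(RZ^2)^{1/2}Q^{-1/4}=Z^{285}R^{5/2}Q^{-1/4}\le Z^{285}Q^{-5\eps/2}\le1/Z.
\end{equation}
Therefore
\begin{equation}\label{eq:g}
\Sb\big[|E_q(g_1+c)|^2\big]\lea1/Z.
\end{equation}

From $E_qf=E_qu+E_qg$ we get
\[
|E_qf|^2\le2|E_qf||E_qu|+|E_qg|^2.
\]
On a class containing no point of $\Bcal$ we have $E_qg=E_q(g_1+c)+E_qh_1$, and we use \eqref{eq:u}, \eqref{eq:h} and \eqref{eq:g}. On the other classes we use $w_q\lea1$ and Lemma~\ref{lem:B}. The result is $\Sb[|E_qf|^2]\lea Z^{-1/2}$.

Since $M<q$, we have $\Delta(\alpha*\beta;q,a_q)=\sum_m\alpha(m)\Delta(\beta;q,a_q\overline m)$. By Lemma~\ref{lem:f},
\[
\Ecal(\alpha*\beta;Q)\ll QM\big(R\,\Sb[|E_qf|]+D^3\big)\lea xZ^{-1/4}.
\]
This is Theorem~\ref{thm:main}. \qed

\section{The correlation sum}\label{sec:corr}
We now prove Theorem~\ref{thm:corr}. By rescaling $f$ and $f_1$ we may assume that $B=1$.

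\subsection{Removing the large function by Cauchy--Schwarz}
Put $f_2=f$ and $f_3=\overline f$, and let $\mathbf r=(r_1,r_2,r_3)$ run over the integer triples with $0<|r_i|<R$. Expanding \eqref{eq:g1} gives
\[
E_qg_1(y)=\frac1{R^3}\sum_{\mathbf r}\Phi_{\mathbf r}(y),\qquad \Phi_{\mathbf r}(y)=\frac1N\sum_{k\in\Z}f_1(k)\,T_{\mathbf r}(k,y),
\]
where
\[
T_{\mathbf r}(k,y)=\sum_{\substack{1\le n\le N,\ v\sim Q\\ n+r_1v=k,\ n\equiv y\bmod q}}f_2(n+r_2v)f_3(n+r_3v).
\]
For $t\in\Z/q\Z$ put
\[
G_{\mathbf r,t}(y)=\frac1N\sum_{k\in\Z}T_{\mathbf r}(k,y)\overline{T_{\mathbf r}(k,y+t)}.
\]
The dependence on $q$ is suppressed, and we write $W=W^{(q)}$. The Cauchy--Schwarz inequality in the arguments of the two factors $f_1$ gives
\begin{equation}\label{eq:CS}
\big|\E[W\Phi_{\mathbf r}\overline{\Phi_{\mathbf r'}}]\big|^2\le\|f_1\|^4\ \E_t\E_y\,W_t(y)\,G_{\mathbf r,t}(y)\overline{G_{\mathbf r',t}(y)}.
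\end{equation}
The constant $c_q$ has the same form as $\Phi_{\mathbf r}$, with $c_q\ind_{[1,N]}$ in place of $f_1$ and with $T(k,y)=\ind_{[1,N]}(k)$. So the analogue of \eqref{eq:CS} holds when either factor is replaced by $c_q$, the corresponding function $G$ being $1$.

\subsection{The Fourier coefficients of the kernel}
Let $\mathbf A$ denote the averaging operator $Q^{-1}\sum_{q\sim Q}R^{-3}\sum_{\mathbf r}\E_t$.

\begin{lemma}\label{lem:G}
We have $\|G_{\mathbf r,t}\|_A\lea1$ for all $q$, $\mathbf r$ and $t$. There is a decomposition
\[
G_{\mathbf r,t}=\E G_{\mathbf r,t}+G^{(1)}_{\mathbf r,t}+G^{(2)}_{\mathbf r,t}
\]
such that $\mathbf A\|G^{(1)}_{\mathbf r,t}\|_A\lea1/R$ and $\mathbf A\|G^{(2)}_{\mathbf r,t}\|_2^2\lea1/Q$.
\end{lemma}
\begin{proof}
Two pairs with the same value of $n+r_1v$ have the form $(n,v)$ and $(n+r_1u,v-u)$ with $|u|<Q$. For $i=2,3$ put
\[
s_i=r_i-r_1,\qquad F_i(m)=f_i(m)\overline{f_i(m-s_iu)}.
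\]
Then $\int|\widehat{F_i}|^2\le N$, and $F_i$ depends on $s_i$ and $u$ only. We have
\[
\widehat{G_{\mathbf r,t}}(b)=\sum_{\substack{|u|<Q\\ r_1u\equiv t\bmod q}}\frac1{qN}\sum_{n\in I}\sum_{v\in I'}F_2(n+r_2v)F_3(n+r_3v)\,\e(-bn/q),
\]
where $I\subset[1,N]$ and $I'\subset(Q,2Q]$ are intervals depending on $r_1$ and $u$. At most two values of $u$ occur. By Fourier inversion, the term with a given $u$ equals
\begin{equation}\label{eq:int}
\iint\widehat{F_2}(\theta_2)\widehat{F_3}(\theta_3)\,\phi_b(\theta_2,\theta_3)\,d\theta_2\,d\theta_3,
\end{equation}
where
\[
\phi_b\ll\Kcal_b:=\kappa_N(\theta_2+\theta_3-b/q)\,\kappa_Q(r_2\theta_2+r_3\theta_3).
\]
We need three estimates for $\Kcal_b$.

First, fix $\theta_2$ and substitute $\theta_3=\xi+b/q-\theta_2$. Since $q\nmid r_3$, the sum over $b$ of the second factor is $\lea1$. Hence $\sum_b\int\Kcal_b\,d\theta_3\lea1/N$, and the same holds with the two variables exchanged. By Schur's test, the sum over $b$ of the absolute values of \eqref{eq:int} is $\lea1$. This is the first assertion of the lemma.

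Second, if $r_2\ne r_3$, the same substitution gives for every $b$
\begin{equation}\label{eq:K2}
\iint\Kcal_b\,d\theta_2\,d\theta_3\lea\frac1{NQ}.
\end{equation}

Third, fix $s_2,s_3$ and measurable sets $U_2,U_3\subset\R/\Z$. We claim that
\begin{equation}\label{eq:K3}
\frac1Q\sum_{q\sim Q}\frac1R\sum_{r_1}\ \sum_{b\ne0}\ \iint_{U_2\times U_3}\Kcal_b\lea\frac1N\Big(|U_2||U_3|+\frac{(|U_2||U_3|)^{1/2}}R\Big),
\end{equation}
where $r_1$ runs over the values for which $(r_1,r_1+s_2,r_1+s_3)$ is one of our triples. The fractions $b/q$ with $b\ne0$ are $(2Q)^{-2}$-spaced, so
\[
\frac1Q\sum_{q\sim Q}\sum_{b\ne0}\kappa_N(\xi-b/q)\lea\frac QN=\frac1R
\]
for every $\xi$. The function $Q\kappa_Q$ is bounded by a constant times the sum of the Fej\'er kernels of dyadic orders up to $Q$. Hence
\[
\sum_{r_1}\iint_{U_2\times U_3}\kappa_Q(r_2\theta_2+r_3\theta_3)\lea\frac1Q\sum_{r_1}\sum_{|j|<Q}\big|\widehat{\ind}_{U_2}(r_2j)\,\widehat{\ind}_{U_3}(r_3j)\big|.
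\]
In the double sum, $j=0$ contributes $O(R|U_2||U_3|)$. For $j\ne0$, each integer occurs $\lea1$ times as $r_2j$, and likewise as $r_3j$. By the Cauchy--Schwarz inequality and Parseval's identity these terms contribute $\lea(|U_2||U_3|)^{1/2}$. This proves \eqref{eq:K3}.

We now define the decomposition. If $r_2=r_3$, put all nonzero frequencies into $G^{(1)}$. Such triples form a proportion $O(1/R)$, so their contribution is acceptable by the first assertion.

Otherwise fix $u$, $s_2$ and $s_3$. For $i=2,3$ split $\R/\Z$ into $O(\log x)$ sets $U_i$, each with a number $L_i\ge1$ such that $|\widehat{F_i}|\le L_i$ on $U_i$ and $|U_i|\ll N/L_i^2$. It suffices to take the set where $|\widehat{F_i}|\le1$ and the dyadic level sets above it. These sets do not depend on $q$ or $r_1$. The part of \eqref{eq:int} coming from $U_2\times U_3$ is $O(\gamma(b))$, where $\gamma(b)=L_2L_3\iint_{U_2\times U_3}\Kcal_b$. By \eqref{eq:K2} and \eqref{eq:K3},
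\[
\gamma(b)\lea\frac{L_2L_3}{NQ},\qquad \frac1Q\sum_{q\sim Q}\frac1R\sum_{r_1}\sum_{b\ne0}\gamma(b)\lea\frac N{L_2L_3}+\frac1R.
\]
If $L_2L_3\ge NR$, the average of $\sum_{b\ne0}\gamma(b)$ is $\lea1/R$, and we assign this part, for $b\ne0$, to $G^{(1)}$. If $L_2L_3<NR$, multiplying the two bounds shows that the average of $\sum_{b\ne0}\gamma(b)^2$ is $\lea1/Q$, and we assign it to $G^{(2)}$. Since
\[
\E_t\sum_{\substack{|u|<Q\\ r_1u\equiv t\bmod q}}=\frac1q\sum_{|u|<Q},
\]
averaging over $u$, $s_2$ and $s_3$ finishes the proof.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:corr}}
Write $G$ and $G'$ for the two kernels in \eqref{eq:CS}. They are $\lea1$ pointwise, so the term $t=0$ contributes $\lea H/Q$ to the average there. For $t\ne0$ we write
\[
G\overline{G'}=\E G\,\overline{\E G'}+(G-\E G)\overline{G'}+\E G\,\overline{(G'-\E G')}.
\]
We use $|\E[W_tF]|\le\max_b|\widehat{W_t}(b)|\,\|F\|_A$ for the parts containing $G^{(1)}$ or $G'^{(1)}$, and the Cauchy--Schwarz inequality for those containing $G^{(2)}$ or $G'^{(2)}$. By Lemmas~\ref{lem:W} and~\ref{lem:G},
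\[
\E[W_tG\overline{G'}]\lea|\E W_t|+\frac{H^2}{\sqrt Q}\big(\|G^{(1)}\|_A+\|G'^{(1)}\|_A\big)+\|W_t\|_2\big(\|G^{(2)}\|_2+\|G'^{(2)}\|_2\big).
\]
Lemma~\ref{lem:W} also gives
\[
\E_t|\E W_t|^2=\sum_b|\widehat W(b)|^4\ll H^2/Q,\qquad \E_t\|W_t\|_2^2=\|W\|_2^4\ll H^2.
\]
By Lemma~\ref{lem:G}, the average of \eqref{eq:CS} over $q$, $\mathbf r$ and $\mathbf r'$ is therefore
\[
\lea\|f_1\|^4\big(H+H^2/R\big)Q^{-1/2}.
\]
The constant function $1$ trivially satisfies Lemma~\ref{lem:G}. So the terms involving $c_q$ obey the same bound, with $C^2\|f_1\|^2$ or $C^4$ in place of $\|f_1\|^4$. Expanding $|E_qg_1+c_q|^2$ and applying the Cauchy--Schwarz inequality in $q$, $\mathbf r$ and $\mathbf r'$ gives Theorem~\ref{thm:corr}. \qed

\section{Proof of the application to primes}\label{sec:app}
In this section $\eps>0$ is small, $x$ is large in terms of $\eps$, and $x^{1/2-\delta}\le Q\le x^{1/2+\delta}$, where $\delta>0$ is sufficiently small in terms of $\eps$.

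\subsection{Convolutions with a smooth factor}
\begin{lemma}\label{lem:smooth}
Let $\alpha$ and $\beta$ be bounded by $1$ and supported on $\ell\le x^{9/20+\eps}$ and $m\le x^{11/40-\eps}$. Let $F$ be the restriction of $\alpha*\beta*1$ to $(x,2x]$. Then $\Ecal(F;Q)\ll x^{1-\eps/500}$.
\end{lemma}
\begin{proof}
Put $\eta=\eps/100$. Let $\psi$ be smooth, equal to $1$ on $[1,2]$ and supported on $[1-x^{-\eta},2+x^{-\eta}]$, with $\psi^{(j)}\ll_jx^{j\eta}$. By Lemma~\ref{lem:ls}, replacing the sharp cutoff by $\psi(n/x)$ changes $\Ecal$ by $\lea x^{1+\delta-\eta/2}$. We may restrict to $\ell\sim L$ and $m\sim M$, where $L\le x^{1/2-\eps}$ and $LM^2\le x^{1-\eps}$.

Both $\ell$ and $m$ are smaller than $q$, and Poisson summation gives
\[
\sum_{k\equiv a\overline{\ell m}\bmod q}\psi\Big(\frac{\ell mk}x\Big)=\sum_{h\in\Z}\e\Big(\frac{ha\overline{\ell m}}q\Big)\int_\R\psi\Big(\frac{\ell mqs}x\Big)\e(-hs)\,ds.
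\]
The term $h=0$ does not depend on $a$, so it cancels in $\Delta$. The remaining part of $\Delta$ is at most twice the maximum over $a$ of the total contribution of $h\ne0$. The terms with $|h|>K:=x^{2\eta-1}LMQ$ are negligible, so we may assume that $K\ge1$. Note that $K\le M$ and $4KM\le Q$.

The integral is supported on $0<s\ll x^{2\eta}/K$, and Mellin inversion of $\psi$ separates $\ell$, $m$ and $q$ at a cost $O(\log x)$. H\"older's inequality in $q$ and $\ell$, followed by Lemma~\ref{lem:fourth}, then bounds the contribution to $\Ecal$ by
\[
\lea\frac{x^{2\eta}}K(QL)^{3/4}\big((Q^2+KM^3)K^2M^2\big)^{1/4}.
\]
The fourth power of this is at most
\[
x^{6\eta}\big(x^2Q^3L+xQ^2L^2M^4\big)\ll x^{4+6\eta+3\delta-\eps},
\]
which is more than enough.
\end{proof}

\subsection{Admissible functions}
Call $10\log d/\log x$ the \emph{size} of an integer $d$. Let $\Xcal$ be the set of $n\sim x$ with $P^-(n)\ge x^{1/30}$ that have a divisor whose size is within $30\eps$ of one of $1$, $11/4$, $9/2$ and $5$.

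\begin{lemma}\label{lem:X}
For $q\sim Q$ and $q\nmid a$, the number of $n\in\Xcal$ with $n\equiv a\bmod q$ is $O(\eps x/(q\log x))$, with an absolute implied constant.
\end{lemma}
\begin{proof}
Write $n=k_1k_2$ with $k_i\sim K_i$. It suffices to consider $O(\eps\log x)$ pairs $K_1,K_2$, all with $K_1K_2\asymp x$ and $K_i\ge x^{1/11}$. Majorize each range by a fixed smooth function. Majorize each condition $P^-(k_i)\ge x^{1/30}$ by upper bound sieve weights $\lambda_d$ with $|\lambda_d|\le1$, $d\le x^{1/100}$ and $\sum_d\lambda_d/d\ll1/\log x$, see \cite[Lemma~6.3]{IK}.

By Poisson summation in both variables and Weil's bound, the smoothed number of solutions of $k_1k_2\equiv a\bmod q$ with $d_i\mid k_i$ is
\[
c\,\frac{(q-1)K_1K_2}{q^2d_1d_2}+O\Big(q^{1/2}+\frac{K_1+K_2}q\Big)
\]
with an absolute constant $c$. So each pair $K_1,K_2$ contributes $O(x/(q\log^2x))$.
\end{proof}

We call a function $F$ on $(x,2x]$ \emph{admissible} if $F=F_1+F_2$, where $\Ecal(F_1;Q)\ll x^{1-2\delta}$ and $|F_2|\le C\ind_\Xcal$ with an absolute constant $C$.

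Put $z=x^{1/10-2\eps}$, $L=x^{9/20}$ and $M=x^{11/40-\eps}$. For $n\sim x$ with $P^-(n)\ge z$ we count the following ordered factorizations, in which $n_1,n_2,m>1$:
\begin{align*}
C_1(n)&=\#\{n=n_1k:\ n_1\le L\},\\
C_2(n)&=\#\{n=n_1n_2k:\ n_1n_2\le L\},\\
C_3(n)&=\#\{n=n_1mk:\ n_1\le L,\ m\le M,\ n_1m>x^{1/2}\},\\
C_4(n)&=\#\{n=n_1n_2mk:\ n_1n_2\le L,\ m<n_2<n_1\},\\
C_5(n)&=\#\{n=n_1n_2mk:\ n_1n_2\le L,\ m\le M,\ n_1m>x^{1/2}\}.
\end{align*}
For these $n$ put
\[
\rho=1-C_1+C_2+C_3-6C_4-3C_5,
\]
and put $\rho(n)=0$ otherwise. We call $n\sim x$ \emph{regular} if it is squarefree, $P^-(n)\ge z$, $n\notin\Xcal$, and no divisor of $n$ has size in $[9/2,11/2]$. Let $\rho_0$ be the restriction of $\rho$ to the regular integers.

\begin{lemma}\label{lem:adm}
The function $\rho_0$ is admissible.
\end{lemma}
\begin{proof}
We first treat $\rho$. Each of its six terms counts factorizations $n=\ell mk$ with $\ell\le L$ and $m\le M$. Here $\ell$ is $1$, $n_1$ or $n_1n_2$, and $m=1$ in the first three terms. At most one inequality links $m$ to the factors of $\ell$. Apart from $n\sim x$, the only condition on $k$ is $P^-(k)\ge z$.

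Put $Y=x^{9/20+\eps}$ and $P=\prod_{p<z}p$. Expand the condition on $k$ by the M\"obius function, and multiply $\ell$ by the primes of each divisor in decreasing order until the product exceeds $Y$. This gives the usual identity of Harman's sieve,
\[
\ind_{P^-(k)\ge z}=\sum_{\substack{k=dk',\ d\mid P\\ \ell d\le Y}}\mu(d)-\sum_{\substack{k=dpk',\ dp\mid P,\ p<P^-(d)\\ \ell d\le Y<\ell dp}}\mu(d)\,\ind_{P^-(k')\ge p}.
\]
The first sum is covered by Lemma~\ref{lem:smooth}, with $\ell d$ in place of $\ell$, once the linking inequality has been removed by Lemma~\ref{lem:sep}.

In the second sum, $n$ is the product of $\ell dp$ and $mk'$, and $x^{9/20+\eps}<\ell dp\le x^{11/20-\eps}$. Consider the terms with $\ell dp\notin[x^{1/2-\eps},x^{1/2+\eps}]$. We split both factors into dyadic ranges. By Lemma~\ref{lem:sep} we remove the linking inequality and the conditions $P^-(k')\ge p$ and $n\sim x$. The resulting coefficients are divisor-bounded, and Theorem~\ref{thm:main} applies with $\eps/2$ in place of $\eps$. In the other terms $p\ge x^{1/20-2\eps}$, and $p$ is the least prime factor of $n$. So $n\in\Xcal$, and the number of its representations is bounded absolutely. Hence $\rho$ is admissible.

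It remains to treat $\rho-\rho_0$, which is bounded absolutely. There are $O(x/z)$ integers in its support that are not squarefree, and Lemma~\ref{lem:ls} disposes of them.

Next consider the squarefree $n=p_1\cdots p_j$, with $p_1>\dots>p_j\ge z$, that have a divisor in $[x^{9/20+\eps},x^{1/2-\eps}]$. This property and the value $\rho(n)$ are determined by boundedly many inequalities, each comparing a product of the $p_i$ with another such product or with a fixed number. Fix $j$ and the truth values of these inequalities. Then one fixed subproduct lies in the stated interval, and Lemma~\ref{lem:sep} and Theorem~\ref{thm:main} apply as before.

All other integers in the support of $\rho-\rho_0$ belong to $\Xcal$.
\end{proof}

\subsection{The minorant}
Let $n$ be regular with $j$ prime factors. Call a divisor of $n$ \emph{large} if its size exceeds $11/2$, \emph{small} if its size is less than $9/2$, and \emph{tiny} if its size is less than $11/4$. Of two complementary divisors, one is large and one is small. A divisor is tiny if and only if it is at most $M$. The product of two coprime tiny divisors is small, and the product of two coprime divisors that are not tiny is large.

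The number of unordered factorizations of $n$ into $k$ factors greater than $1$ is the Stirling number $S(j,k)$. For $k=3,4$ let $N_k^*$ be the number of these in which three factors are not tiny.

\begin{lemma}\label{lem:minorant}
We have $\rho_0(n)=1$ for primes $n\sim x$. If $n$ is regular with $j\ge2$ prime factors, then
\[
-24S(j-1,4)-2N_3^*\le\rho_0(n)\le0.
\]
\end{lemma}
\begin{proof}
The first claim is clear. In all five counts $k>1$, and $C_1=S(j,2)$.

A factorization into three factors with a large factor is counted twice by $C_2$. If it has no large factor, then at most one factor is tiny, and $C_3$ counts it twice exactly when there is one. Thus $C_2+C_3=2(S(j,3)-N_3^*)$.

In a factorization into four factors, three of the six pairs have a small product, and no two of these pairs are disjoint. So they form a triangle or a star. The factorizations with a triangle are counted once each by $C_4$. In the case of a star, the three factors other than its center have pairwise large products, so at most one of them is tiny. If there is one, $C_5$ counts the factorization twice, with $n_2$ the center and $m$ the tiny factor. Conversely, in a factorization counted by $C_5$ we have $m<n_1$, and the products $n_1n_2$, $mn_2$ and $kn_2$ are small. Thus $6C_4+3C_5=6(S(j,4)-N_4^*)$.

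By the recurrence $S(j,k)=kS(j-1,k)+S(j-1,k-1)$,
\[
1-S(j,2)+2S(j,3)-6S(j,4)=-24S(j-1,4)\qquad(j\ge2).
\]
Hence $\rho_0(n)=-24S(j-1,4)-2N_3^*+6N_4^*$, which gives the lower bound.

For the upper bound we may assume that $j\ge4$, so that $p=P^-(n)$ is tiny. Among the factorizations counted by $N_4^*$, at most $4S(j-1,4)$ do not have $p$ as a factor by itself. From each of the others we obtain three factorizations counted by $N_3^*$, by multiplying $p$ into another factor, and all of these are distinct. So $N_4^*\le4S(j-1,4)+N_3^*/3$, as required.
\end{proof}

\subsection{The mean value of the minorant}
\begin{lemma}\label{lem:mean}
For large $x$ we have $\sum_n\rho_0(n)\ge0.32\,x/\log x$.
\end{lemma}
\begin{proof}
For regular $n=p_1\cdots p_j$, the numbers $y_i=10\log p_i/\log n$, in decreasing order, satisfy
\[
y_1\ge\dots\ge y_j>1,\qquad\sum_iy_i=10,\qquad\text{no subsum lies in }(9/2,11/2).
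\]
In particular $j\le9$. By Lemma~\ref{lem:minorant} and the prime number theorem, the sum in question is at least $(1-\Lcal_3-\dots-\Lcal_9+o(1))x/\log x$, where
\[
\Lcal_j=10\int\big(24S(j-1,4)+2N_3^*\big)\frac{dy_1\cdots dy_{j-1}}{y_1\cdots y_j}
\]
and the integral is over the region just described. We use the words large, small and tiny also for subsums. Always $y_1\cdots y_j\ge11-j$ and $|\sum_i\pm y_i|\ge1$.

The gaps $g_i=y_i-y_{i+1}$ are coordinates on the region. We have $dy_1\cdots dy_{j-1}=j^{-1}dg_1\cdots dg_{j-1}$ and $\sum_iig_i\le10-j$. The simplex $g_i\ge0$, $\sum_ic_ig_i\le\sigma$ therefore has volume
\[
[\sigma;c_1,\dots,c_{j-1}]:=\frac{\sigma^{j-1}}{j!\,c_1\cdots c_{j-1}},
\]
which we abbreviate to $[\sigma]$ when $c_i=i$. If replacing $y_i$ by $y_{i+1}$ turns a large subsum into a small one, then $g_i\ge1$.

\emph{Three primes.} The integrand vanishes unless $y_3\ge11/4$. This part has volume at most $[7/4]<0.2553$, and there $y_1y_2y_3\ge34$. So $\Lcal_3\le0.151$.

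\emph{Four primes.} A factorization counted by $N_3^*$ corresponds to coordinates $a\ge a'\ge11/4$ and $b\ge b'\ge1$ with $s:=b+b'\ge11/4$. Put $p=a-a'$ and $r=b-b'$. The measure is $\frac14\,dp\,dr\,ds$, and
\[
p\le9/2-s,\qquad r\le s-2,\qquad|p-r|\ge1.
\]
In the coordinates $p,r,s$, the part with $p\ge r+1$ has volume at most $(3/4)^3/6$, and the part with $r\ge p+1$ has volume $(3/2)^3/12$. Also $aa'bb'\ge\frac{11}4(\frac{29}4-s)(s-1)\ge21.6$. So $\Lcal_4\le0.082$.

\emph{Five primes.} At most two of the $y_i$ are not tiny, so $N_3^*\le7$ and the weight is at most $38$. If $y_1$ is large, then $y_2+\dots+y_5\le9/2$, which gives a volume of $2^{-4}/4!^2<1.09\cdot10^{-4}$. If $y_1$ is small, then $y_1\cdots y_5\ge45/4$, and there are four cases.
\begin{itemize}
\item $y_1+y_5$ is large. The volume is at most $\frac1{4!\,3!}\int_4^{9/2}(3y_1-12)^3\,dy_1=(3/2)^4/1728$.
\item $y_1+y_2$ is small. This means $3g_1+6g_2+4g_3+2g_4\le5/2$, and the volume is at most $[5/2;3,6,4,2]$.
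\item $y_1+y_2$ is large and $y_1+y_3$ is small. Then $g_2\ge1$ and $3g_1+g_2+4g_3+2g_4\le5/2$, so the volume is at most $[3/2;3,1,4,2]$.
\item $y_1+y_3$ is large and $y_1+y_5$ is small. Then $g_3\ge1$ or $g_4\ge1$. Also $g_1\ge1$, because a large $y_2+y_3$ would force $\sum_iy_i>10$. The volume is at most $[1]$.
\end{itemize}
These four volumes add up to less than $7.3\cdot10^{-3}$. So
\[
\Lcal_5\le380\Big(\frac{7.3\cdot10^{-3}}{11.25}+\frac{1.09\cdot10^{-4}}6\Big)\le0.254.
\]

For $j\ge6$ we use $N_3^*\le S(j,3)$. The weights are then at most $420$, $2162$, $10332$ and $46874$ for $j=6,7,8,9$.

\emph{Six primes.} Here $g_5<1$. The part with $g_3\ge1$ has volume at most $[1]$. Suppose that $g_3<1$. The numbers $g_1\pm g_3\pm g_5$ avoid $(-1,1)$, and changing one sign moves them by less than $2$. Hence $g_1\ge1+g_3+g_5$. The part with $g_2\ge1$ again has volume at most $[1]$.

In what remains $g_2,\dots,g_5<1$, so the sums $y_1+y_i$ are all small or all large. If they are small, then $2g_1+4g_2+3g_3+2g_4+g_5\le7/2$. Substituting $g_1=1+g_3+g_5+g_1'$ bounds the volume by $[3/2;2,4,5,2,3]$. If they are large, then $y_2+\dots+y_5\le9/2$ and $y_6\le9/8$, so the volume is at most $2^{-7}/4!^2$. The total is less than $8.1\cdot10^{-5}$, and $\Lcal_6\le0.069$.

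\emph{Seven primes.} The parts with $g_1\ge1$ and with $g_2\ge1$ have volumes at most $[2]$ and $[1]$. Up to a null set, all gaps are less than $1$ in the rest. There all sums of three coordinates are small, since $y_5+y_6+y_7$ is. The condition $y_1+y_2+y_3\le9/2$ then bounds the volume by $[3/2;4,8,12,9,6,3]$. The total is less than $1.8\cdot10^{-5}$, and $\Lcal_7\le0.098$.

\emph{Eight and nine primes.} The trivial volume bound $[10-j]$ gives $\Lcal_8+\Lcal_9\le0.022$.

Altogether $\Lcal_3+\dots+\Lcal_9\le0.676$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
Write $\rho_0=F_1+F_2$ as provided by Lemma~\ref{lem:adm}. For all but $O(Qx^{-\delta})$ primes $q\sim Q$ we have $|\Delta(F_1;q,a)|\le x^{1-\delta}/Q$ for every $a\not\equiv0\bmod q$. By Lemma~\ref{lem:X}, $\Delta(F_2;q,a)\ll\eps x/(q\log x)$ with an absolute constant. The multiples of $q$ contribute $O(x/q)$ to $\sum_n\rho_0(n)$. For the remaining $q$, Lemmas~\ref{lem:minorant} and~\ref{lem:mean} therefore give
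\[
\pi(2x;q,a)-\pi(x;q,a)\ge\sum_{n\equiv a\bmod q}\rho_0(n)\ge\big(0.32-O(\eps)-o(1)\big)\frac x{\varphi(q)\log x}.
\]
The theorem follows on taking $\eps$ to be a small absolute constant.
\end{proof}

\section{Conclusion and future work}\label{sec:conclusion}

\subsection{The range of the lengths}
The exponent $9/20$ comes from the factor $R^{5/2}Q^{-1/4}$ in \eqref{eq:critical}. An asymptotic formula in Theorem~\ref{thm:primes} would require estimates for products of five factors near $x^{1/5}$, which correspond to $R=Q^{1/5}$. It would also require a treatment of exactly balanced configurations, such as four factors near $x^{1/4}$. Our argument reaches neither. We have not tried to optimize $\delta$ or the constant $3/10$.

\subsection{Other moduli and other sets of classes}
The primality of $q$ is used in Lemmas~\ref{lem:ls}, \ref{lem:W} and~\ref{lem:fourth}, and to invert the slopes $r_i$ in Section~\ref{sec:corr}. We expect that composite moduli can be included under a Siegel--Walfisz hypothesis, but we have not proved this. The sets $S_q$ enter the proof of Theorem~\ref{thm:main} only through Lemma~\ref{lem:W}. The same proof therefore applies to any sets of $M$ residue classes that have a majorant with those properties.

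\end{document}
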